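\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
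\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fV}{\mathfrak{V}}

\begin{document}
\setcounter{tocdepth}{1}

\title{Deformations of isocrystals and Chern classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p$, and assume that $X$ lifts to characteristic $0$. We prove that every isocrystal on $X$ deforms to a convergent one. It follows that the Chern classes of crystals, taken in the integral Chow ring, are algebraically equivalent to torsion classes of order prime to $p$. In particular, their syntomic Chern classes vanish integrally in every positive weight, which answers a question of Bhatt for such $X$. The proof compares Monge--Amp\`ere volumes on the $p$-adic moduli space of flat bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a smooth projective complex variety, every flat bundle can be deformed to one underlying a complex variation of Hodge structure. This theorem of Simpson \cite{SimHiggs} reduces questions about discrete invariants of flat bundles to Hodge theory. In characteristic $p$, flat bundles are replaced by crystals, and the $\mathbf{C}^*$-action behind Simpson's proof is replaced by Frobenius pullback. The latter is a discrete operation which cannot be inverted, so it produces no deformations by itself. In this paper we prove a deformation theorem for crystals on liftable varieties, and we apply it to Chern classes.

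Throughout, $k$ is an algebraically closed field of characteristic $p$ and $W=W(k)$. A smooth projective connected $k$-variety is {\em liftable} if it is the special fibre of a smooth projective scheme over the ring of integers of a finite extension of $W[1/p]$. There is no condition on $p$ or on the ramification.

\subsection{Chern classes}

Esnault--Shiho \cite{ESChern} proved that locally free crystals have trivial crystalline Chern classes, and Bhatt \cite{Bhatt} extended this to crystals of perfect complexes. In analogy with Reznikov's theorem, Bhatt asked whether the finer syntomic Chern classes also vanish on smooth proper $k$-varieties \cite[Question 1.2]{Bhatt}. For liftable varieties, we obtain this from a statement about algebraic cycles:

\begin{theorem}[Chern classes of crystals, Theorem~\ref{ChernMain}]
\label{IntroChern}
Let $X/k$ be liftable, and let $E$ be a perfect complex on $X$ that lifts to a crystal of perfect complexes on $(X/W)_\crys$. Then for all $i>0$:
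\begin{enumerate}
\item The class $c_i(E)\in\CH^i(X)$ is the sum of an algebraically trivial class and a torsion class of order prime to $p$. In particular, it admits a compatible system of $p$-power divisions.
\item We have $c_i^\Syn(E)=0$ in $H^{2i}_\Syn(X,\mathbf{Z}_p(i))$.
\end{enumerate}
\end{theorem}

The theorem applies to any coherent sheaf that lifts to a $p$-torsionfree coherent crystal. Both summands in (1) already occur for line bundles.

The previously known cases of (2), none of which needs a lift, are collected in \cite[Remark 5.11]{Bhatt}. It holds modulo torsion, it holds for $i=1$ by an argument of Petrov--Vologodsky, and it holds for convergent crystals, which are infinitely divisible by Frobenius up to isogeny (compare \cite{ESConv}). In the direction of (1), Langer \cite{Langer} obtained results with rational coefficients for semistable flat bundles by iterating the Higgs--de Rham flow. Such an iteration multiplies $c_i$ by powers of $p$, so it cannot see the $p$-torsion at issue in Bhatt's question.

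Our method needs the lift, and we do not settle the question for arbitrary smooth proper varieties; see Remark~\ref{NonLift}.

\subsection{Deformations}

To control $p$-torsion, one would like to run Frobenius backwards. This becomes possible after a deformation. Here isocrystals have coefficients in the completed algebraic closure $C$ of $W[1/p]$, and a deformation is a chain of families over connected affinoids (see \S\ref{sec:Isoc}).

\begin{theorem}[Isocrystals deform to convergent isocrystals, Corollary~\ref{Deform}]
\label{IntroDeform}
Let $X/k$ be liftable.
\begin{enumerate}
\item Every isocrystal on $X$ deforms to a convergent isocrystal with coefficients in a complete extension of $C$.
\item In each rank there are finitely many deformation classes of isocrystals, and Frobenius pullback permutes them.
\end{enumerate}
\end{theorem}

Let $X_C$ be the geometric generic fibre of a lift with ramification index $e$, and let $M$ be the moduli space of rank $n$ flat bundles on $X_C$. Write the generic radius of convergence of a flat bundle as $|p|^{s}$ with $s\geq0$, so that convergent isocrystals are the points with $s=0$. Theorem~\ref{IntroDeform} comes from the following property of $s$.

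\begin{theorem}[The radius of convergence can be raised to $1$, Theorem~\ref{Gap}]
\label{IntroGap}
Let $Z$ be an irreducible component of $M$, and let $0<c<1/e$. Every connected component of $\{s<c\}\subset Z^{\mathrm{an}}$ contains a point with $s=0$.
\end{theorem}

\begin{example}[Some bound on $c$ is needed]
Let $\cX/W$ be a Godeaux--Serre quotient of a complete intersection by a free action of $\mu_p$. The associated line bundle of order $p$ is an isolated point of $M$. Its connection form is locally $\frac1p\,d\log f$ with $d\log f$ nonzero modulo $p$, so $s=p/(p-1)$.
\end{example}

The idea of the proof is as follows. The function $s$ is plurisubharmonic and proper on $Z^{\mathrm{an}}$. Frobenius is injective, divides $s$ by $p$, and multiplies the class of an ample line bundle $L$ by $p$. It should therefore multiply the volume $\int c_1(L)^a\wedge(dd^cs)^b$ by $p^{a-b}$. The Hitchin map, which describes $Z$ at infinity, has image of at most half the dimension of $Z$. This forces each component of $\{s<c\}$ to have positive volume for some $a\geq b$. If such a component missed $\{s=0\}$, infinitely many of its Frobenius iterates would be disjoint, and their total volume would be infinite. But the total volume is bounded by intersection numbers.

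The closest earlier work on this moduli problem is by Abe--Yu \cite{AY}. For liftable varieties over finite fields, they construct Frobenius pullback as an \'etale map on an open subset of $M^{\mathrm{an}}$, establish the continuity and Frobenius equivariance of the radius along with a compactness statement, and prove a fixed point formula. We reprove the foundational facts in the form needed here. For isolated points of $M$, our volume count becomes a pigeonhole argument of the kind used by Esnault--Groechenig \cite{EG}. Pairing an expanded current with a contracted one is an idea borrowed from the dynamics of H\'enon maps \cite{BS}.

\begin{notation}
Fix a liftable $X$ of dimension $d\geq1$ and a lift $\cX$ with ramification index $e$. Write $X_C$ for its geometric generic fibre, and fix a rank $n\geq1$. We normalize $|p|=p^{-1}$ and take logarithms to the base $p$. For $\epsilon\in\mathbf{Q}$, let $\varpi_\epsilon\in C$ be an element of absolute value $|p|^\epsilon$. Fix an isometric automorphism $\sigma$ of $C$ extending the Frobenius of $W$.

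Analytic spaces are reduced, separated, strictly $C$-analytic Berkovich spaces. From \S\ref{sec:Isoc} on, a $C$-variety and its analytification are denoted by the same letter.
\end{notation}

\section{Moduli of flat bundles in characteristic $0$}

This section concerns only $X_C$. Its purpose is to cover each component of $M$ by a compactified family of flat bundles whose boundary divisor has small numerical dimension (Proposition~\ref{Families}). We use the following results of Simpson, which carry over from $\mathbf{C}$ to $C$ by the Lefschetz principle.

\begin{theorem}[Simpson]
\label{Simpson}
Consider integrable $\lambda$-connections on $X_C$ that are semistable with vanishing rational Chern classes. They are locally free, and for fixed $\lambda$ they form an abelian category.
\begin{enumerate}
\item Those of rank $n$, framed at a base point $x$, have a fine moduli scheme $R_\Hod\to\mathbf{A}^1$. It has a good quotient $M_\Hod$ by $\GL_n$, which identifies objects with the same semisimplification. The fibres of $M_\Hod$ over $1$ and $0$ are $M$ and the moduli space $M_\Dol$ of Higgs bundles.
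\item The map $M_\Hod\to\mathbf{A}^1$ is \'etale locally a product.
\item Let $M^*_\Hod$ be the complement of the locus of nilpotent Higgs bundles. The quotient $[M^*_\Hod/\mathbf{G}_m]$ for the scaling action is a proper Deligne--Mumford stack.
\end{enumerate}
\end{theorem}
\begin{proof}
See \cite{SimHiggs,SimModuli} and \cite[\S\S 4, 9, 11]{SimHodge}.
\end{proof}

\begin{construction}[The polarization]
\label{Polarization}
Choose a smooth relative curve $\cY\subset\cX$ that is a complete intersection of ample divisors, with special fibre $Y$. The GIT construction \cite[I, \S4]{SimModuli} equips the moduli space of flat bundles on $\cY_C$ with an ample determinant line bundle. Restriction from $X_C$ to $\cY_C$ is quasi-finite on moduli spaces by the Lefschetz theorem, so a power of this bundle pulls back to a very ample line bundle $L$ on $M$. By construction, there is a $\mathbf{Z}$-linear combination $u$ of the line bundles $\cO_\cY(j)$, with Euler characteristic $\chi(Y,u)=0$, such that
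\begin{equation}
\label{eq:det}
g^*L\simeq\det R\Gamma(\cY_C,\cE\otimes u)
\end{equation}
functorially for every family $\cE$ with classifying map $g$. Fix a finite dimensional space $H\subset H^0(M,L)$ that immerses $M$ in a projective space.
\end{construction}

Let $h:M_\Dol\to\bigoplus_{j=1}^nH^0(X_C,\mathrm{Sym}^j\Omega^1)$ be the Hitchin map, given by the characteristic polynomial. For components meeting the stable locus, the next statement follows from a theorem of Arapura \cite[Theorem 4.11]{Arapura}. We give a proof covering all components, using the classical device of twisting on the spectral cover.

\begin{proposition}
\label{Half}
Every irreducible component $Z_0$ of $M_\Dol$ satisfies $\dim h(Z_0)\leq\frac12\dim Z_0$.
\end{proposition}
\begin{proof}
We may work over $\mathbf{C}$; call the variety $S$. A Higgs bundle with characteristic polynomial $b$ is a coherent sheaf on $T^*S$. Its reduced support $\Sigma_b$ depends only on $b$, and each component of $\Sigma_b$ is finite and surjective over $S$. Over a suitable \'etale cover $B$ of a smooth dense open subset of $h(Z_0)$, there is a smooth projective family $\widetilde\Sigma\to B$ of resolutions of the $\Sigma_b$. After shrinking $B$, the images
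\[ I_b=\mathrm{im}\big(H^1(\Sigma_b,\mathbf{C})\to H^1(\widetilde\Sigma_b,\mathbf{C})\big)\]
form a sub-variation of Hodge structure.

We first show that $\dim I_b^{1,0}\geq\dim B$. Let $\eta$ be the tautological $1$-form on $T^*S$. Holomorphic forms on smooth projective varieties are closed, so $\eta$ defines a cocycle in the de Rham complex of a smooth projective hypercover of $\Sigma_b$. Hence $b\mapsto[\eta|_{\widetilde\Sigma_b}]$ is a section of $I$. Its Gauss--Manin derivative along $v\in T_bB$ is represented by the contraction of $d\eta$ with a lift of $v$ to $\widetilde\Sigma$. Since $d\eta$ vanishes on the fibres, this form on $\widetilde\Sigma_b$ does not depend on the lift, so it is holomorphic. Where $\widetilde\Sigma$ is \'etale over $B\times S$, we have $\eta=\sum\xi_l\,dx_l$ and the form is $\sum v(\xi_l)\,dx_l$. If it vanishes, then $v$ kills all eigenvalues of the Higgs field, hence its characteristic polynomial, so $v=0$. Thus $T_bB$ injects into $I_b^{1,0}$.

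Now take a polystable $E$ giving a general point of $Z_0$, and put $b=h(E)$. A class $\gamma\in H^1(\Sigma_b,\mathbf{C})$ gives a rank one local system $\exp(\gamma)$ on $\Sigma_b$. Tensoring over $\mathbf{C}$ with it is an exact autoequivalence of coherent sheaves supported on $\Sigma_b$, and it preserves the Chern classes of their direct images on $S$. We obtain a holomorphic family of polystable Higgs bundles $E_\gamma$ in $h^{-1}(b)$. It lies in $Z_0$, as $E$ lies on no other component.

Suppose $E_\gamma\simeq E_{\gamma'}$. Pull the two sheaves back to $\widetilde\Sigma_b$ and take determinants. This shows that $\exp(\gamma-\gamma')$ gives a torsion holomorphic line bundle on $\widetilde\Sigma_b$, so the image of $\gamma-\gamma'$ in $I_b^{0,1}$ lies in a countable set. Thus $\gamma\mapsto E_\gamma$ has countable fibres on any linear subspace mapping isomorphically to $I_b^{0,1}$, and
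\[ \dim Z_0-\dim B\geq\dim I_b^{0,1}=\dim I_b^{1,0}\geq\dim B.\qedhere\]
\end{proof}

\begin{proposition}[Compactified families]
\label{Families}
Let $Z$ be an irreducible component of $M$, of dimension $m$. There exist a smooth connected projective variety $T$ of dimension $m$, an effective divisor $D\subset T$, and a vector bundle $\cE$ on $X_C\times T$ with an integrable $T$-linear connection $\nabla:\cE\to\cE\otimes\Omega^1_{X_C}(D)$, such that:
\begin{enumerate}
\item On $T^\circ=T\setminus D$, the classifying map is a proper surjection $\pi:T^\circ\to Z$.
\item At each point of $D$, the Higgs field given by the polar part of $\nabla$ is not nilpotent.
\item The class $D^b$ is numerically trivial for $b>m/2$.
\item The map on $T^\circ$ defined by $H$ extends to $T$. We write $L$ also for the resulting extension of $\pi^*L$.
\end{enumerate}
\end{proposition}
\begin{proof}
We remove automorphisms by a framing, as in King's construction \cite{King}. Consider pairs $(E,v)$ with $v:C^n\to E_x$ linear. They are parametrized by $R_\Hod\times\mathrm{Mat}_n$ modulo $\GL_n$. Let $M'$ be the GIT quotient over $M_\Hod$ for the character $\det$. The centre acts trivially on $R_\Hod$ and by scaling on $\mathrm{Mat}_n$, so all invariant functions come from $M_\Hod$. Hence $M'\to M_\Hod$ is projective. It is surjective because $\det(v)$ is a semi-invariant.

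If $v$ lands in a proper subobject $E'$, then the one-parameter subgroup degenerating $E$ to $E'\oplus E/E'$ and fixing $v$ has determinant of negative weight. All semi-invariants of positive degree then vanish at $(E,v)$. Applying this with $E'=\ker(g-1)$ shows that a semistable pair has no automorphism $g\neq1$. The universal family therefore descends to $M'$, equivariantly for $\mathbf{G}_m$.

By Theorem~\ref{Simpson} (3), the stack $[(M'\times_{M_\Hod}M^*_\Hod)/\mathbf{G}_m]$ is proper. In its open part $M'\times_{M_\Hod}M$, choose a closed subvariety that is surjective and generically finite over $Z$. By Chow's lemma and resolution, its closure has a generically finite cover by a smooth projective variety $T$. Take $D$ to be the divisor of $\lambda$. This gives (1) and (2), and a further modification along $D$ gives (4).

By Theorem~\ref{Simpson} (2), the closure of $\mathbf{G}_m\cdot Z$ in $M_\Hod$ meets $M_\Dol$ in a union of irreducible components of $M_\Dol$ of dimension $m$. By (2), the characteristic polynomial maps $D_{\mathrm{red}}$ to a weighted projective space, and a power of $\cO(D)|_{D_{\mathrm{red}}}$ is pulled back from the image. That image has dimension at most $m/2-1$ by Proposition~\ref{Half}, which gives (3).
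\end{proof}

We fix such data for every component of $M$.

\section{Isocrystals in families}
\label{sec:Isoc}

In this section we set up families of isocrystals, together with their radius of convergence, Frobenius descent and Chern classes. The definitions make no use of $\cX$. This matters when $e$ is large, since a crystal need not define a flat bundle on $X_C$.

\subsection{The radius of convergence}

\begin{construction}[Families with a given radius]
Let $0<\epsilon\leq1$ be rational. An {\em $\epsilon$-chart} is a smooth $p$-adic formal $\cO_C$-scheme $\cU$ with an open immersion $\cU/\varpi_\epsilon\to X\otimes_k\cO_C/\varpi_\epsilon$. For two such charts, the closed tube $[\cU,\cU']_\epsilon\subset\cU_C\times\cU'_C$ is the locus where the two maps to $X$ agree modulo $\varpi_\epsilon$. For an analytic space $V$, an object of $\Isoc_\epsilon(V)$ consists of vector bundles on all the spaces $\cU_C\times V$, with isomorphisms between their pullbacks to $[\cU,\cU']_\epsilon\times V$ satisfying the cocycle condition.

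This is the usual description of convergent isocrystals \cite{Ogus}, with the radius of the tube held fixed. As there, it suffices to use any collection of charts covering $X$. On a chart with \'etale coordinates $x_1,\dots,x_d$, the datum is an integrable $V$-linear connection whose Taylor series $\sum_\nu\partial^{[\nu]}\otimes(x'-x)^\nu$ converges for $|x'-x|\leq|p|^\epsilon$. Here $\partial^{[\nu]}=\partial^\nu/\nu!$. In particular, $\Isoc_\epsilon(V)$ is a full subcategory of $\Isoc_1(V)$.
\end{construction}

Let $\cU$ be a nonempty affine chart with coordinates, let $V$ be affinoid, and let $\cE$ be a rank $n$ bundle on $\cU_C\times V$ with any integrable $V$-linear connection. For $t\in V$, let $|\cdot|_t$ be the Gauss norm on the fibre $\cU_C\times t$. Choose finitely many generators $v_j$ of $\cE$ and $v'_j$ of $\cE^\vee$, and set
\[ a_N(t)=\log\max_{|\nu|\leq N,\ j,\ j'}\big|\langle v'_{j'},\partial^{[\nu]}v_j\rangle\big|_t,\qquad s(t)=\limsup_N\frac{a_N(t)}{N}.\]
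Thus $|p|^{s(t)}$ is the generic radius of convergence of $\cE_t$, capped at $1$. Expanding in an orthonormal basis of $\cO(\cU_C)$ shows that $a_N=\log\max_i|f_i|$ for finitely many $f_i\in\cO(V)$ without common zero.

Give the fibre of $\cE$ at the Gauss point over $t$ the norm $\max_j|\langle v'_j,-\rangle|_t$, and write $\|\cdot\|_t$ for operator norms. The Dwork--Robba theorem \cite[Chapter IV, \S3]{DGS}, applied in an orthonormal basis on a generic disc in the direction $x_l$, states that
\begin{equation}
\label{eq:DR}
\|\partial_l^{[i]}\|_t\leq i^{\,n-1}\max_{0\leq j<n}p^{(i-j)s(t)}\|\partial_l^j\|_t\qquad\text{for all }i\geq1.
\end{equation}
The use of this estimate to prove continuity of the radius goes back to Baldassarri--Di Vizio \cite{BDV}.

\begin{lemma}
\label{Uniform}
We have $a_N\leq Ns+O(\log N)$ uniformly on $V$. As $N$ runs through the powers of $p$, the functions $a_N/N$ converge uniformly to $s$. In particular, $s$ is continuous.
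\end{lemma}
\begin{proof}
By the Leibniz rule, $a_N(t)=\log\max_{|\nu|\leq N}\|\partial^{[\nu]}\|_t+O(1)$, uniformly in $t$ and $N$. The first claim follows from \eqref{eq:DR}. If $N$ is a power of $p$ and $0\leq i<N$, then $(\partial_l^{[N]})^q\partial_l^{[i]}$ is a unit multiple of $q!\,\partial_l^{[qN+i]}$. Since $|q!|\geq p^{-q}$, letting $q\to\infty$ gives $Ns\leq a_N+O(1)$.
\end{proof}

Shrinking $\cU$ does not change $s$. By the lemma, the Taylor series converges on the tube of radius $|p|^\epsilon$ if $s<\epsilon$ on $V$, and only if $s\leq\epsilon$ on $V$. For $\cE\in\Isoc_1(V)$, the function $s$ is therefore independent of the chart.

\begin{definition}
A {\em family of isocrystals} over $V$ is an object of $\Isoc_1(V)$ with $s<1$ everywhere. An {\em isocrystal} is a family over a point. A fibre $\cE_t$ is {\em convergent} if $s(t)=0$; this is the usual notion, with coefficients in the completed residue field of $t$. {\em Deformation equivalence} is the equivalence relation on isocrystals generated by being two fibres of one family over a connected affinoid.
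\end{definition}

\begin{remark}[Isocrystals as flat bundles]
\label{FlatBundles}
The completion of $\cX_{\cO_C}$ is a $1/e$-chart. By GAGA over affinoids, families of isocrystals with $s<1/e$ are thus the same as analytic families of flat bundles on $X_C$ with $s<1/e$. In particular, they have analytic classifying maps to $M$.

Passing to a subquotient of a flat bundle $E$ does not increase $s$. The Rees construction gives a family over the closed unit disc with fibre $E$ away from $0$ and the semisimplification $E^{\mathrm{ss}}$ at $0$. By continuity, $s$ is constant in this family. Hence $s$ descends to $M$.
\end{remark}

\subsection{Frobenius descent}

Given a family $\cE$ over $V$, twist it by $\sigma$ and pull it back along the relative Frobenius $X\to X^\sigma$. This gives a family $F^*\cE$ on $X$, parametrized by $V^\sigma$. The spaces $V^\sigma$ and $V$ differ only in their $C$-structure. Dimensions, properness, degrees, formal models and the measures of \S\ref{sec:MA} are unaffected by this difference, so we drop $\sigma$ from the notation for parameter spaces. The following is a version in families of the Frobenius antecedent theorem of Christol--Dwork \cite{CD}.

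\begin{proposition}
\label{Descent}
The functor $F^*$ is an equivalence from families of isocrystals to families of isocrystals with $s<1/p$, and $s(F^*\cE)=s(\cE)/p$.
\end{proposition}
\begin{proof}
Cover $X$ by affine charts defined over $W$, each with a lift $\varphi:\cU\to\cU^\sigma$ of the relative Frobenius. The tube $[\cU,\cU']_\epsilon$ is defined by inequalities $|f|\leq|p|^\epsilon$, where the $f$ are defined over $W$ and lift equations of the diagonal of $X$. We have $(\varphi\times\varphi')^*f^\sigma\equiv f^p$ modulo $p$. So for $\epsilon\leq1$, the preimage of $[\cU^\sigma,\cU'^\sigma]_\epsilon$ is exactly $[\cU,\cU']_{\epsilon/p}$. The maps $\varphi$ are finite and faithfully flat, so descent gives equivalences $\Isoc_\epsilon(V)\simeq\Isoc_{\epsilon/p}(V)$. These are compatible as $\epsilon$ varies, which implies both claims.
\end{proof}

\subsection{Lattices and Chern classes}

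\begin{construction}[Lattices and their reductions]
\label{Lattices}
Let $\cE$ be a family of isocrystals over a compact $V$ with formal model $\fV$, and choose a rational $\epsilon$ with $\max s<\epsilon<1$. An {\em $\epsilon$-lattice} $\fE$ is a system of $p$-torsionfree coherent models of $\cE$ on $\cU\times\fV$, for all $\epsilon$-charts $\cU$, which are matched by the Taylor isomorphisms on the natural formal models of the tubes. Locally, this is a coherent model stable under the operators $\varpi_\epsilon^{|\nu|}\partial^{[\nu]}$. An $\epsilon$-lattice is also an $\epsilon'$-lattice for $\epsilon<\epsilon'<1$.

Lattices exist. Indeed, these operators tend to $0$, so on an affine chart every coherent model generates a stable coherent model. A stable model on an open subset of the chart can be extended coherently and then made stable, without changing it on that subset. Induction over a finite cover gives a lattice. By formal flattening \cite[Theorem 4.1]{BL}, after an admissible blowup of $\fV$ its strict transform is flat over $\fV$. The fibre of this flat lattice at $t\in V(C)$ is the lattice in $\cE_t$ generated by the original one.

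On $\epsilon'$-charts with $\epsilon'>\epsilon$, the Taylor isomorphisms are the identity modulo the maximal ideal of $\cO_C$. The reductions of $\fE$ therefore glue to a coherent sheaf $\fE_k$ on $X\times\fV_k$. Lifts of Frobenius are flat, so a flat lattice $\fE$ gives a flat lattice $F^*\fE$ in $F^*\cE$. Its reduction is the pullback of $\fE_k^\sigma$ along the relative Frobenius of $X$.
\end{construction}

\begin{example}[Crystals]
\label{Crystals}
Let $\fE$ be a $p$-torsionfree coherent crystal on $(X/W)_\crys$, and evaluate it on an affine chart defined over $W$. The $p$-curvature is nilpotent, so there is $\kappa>0$ with $\partial^\nu\fE\subset p^{\lfloor\kappa|\nu|\rfloor}\fE$ for all $\nu$. Since $v_p(\nu!)\leq|\nu|-1$ for $\nu\neq0$, the operators $\varpi_\epsilon^{|\nu|}\partial^{[\nu]}$ preserve $\fE\widehat\otimes\cO_C$ when $\epsilon\geq1-\kappa$. Thus $\fE$ defines an isocrystal in our sense, along with a lattice whose reduction is the value $\fE(X)$.
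\end{example}

Let $A^*(X)$ be the Chow ring modulo algebraic equivalence. For an isocrystal $E$, define $c_i(E)\in A^i(X)$ to be the $i$-th Chern class of the reduction of a lattice.

\begin{lemma}
\label{ChernDeform}
The class $c_i(E)$ is independent of the lattice and depends only on the deformation class of $E$. Moreover, $c_i(F^*E)=p^ic_i(E)$.
\end{lemma}
\begin{proof}
For a flat lattice over a connected affinoid, $\fE_k$ is a flat family of sheaves over the connected scheme $\fV_k$. Its fibres thus have algebraically equivalent Chern classes. Given two lattices in $E$, scale them so that $p^N\fE\subset\fE'\subset\fE$. Apply this observation to the flattening of $\fE'+z\fE$ in the constant family over the annulus $|p|^N\leq|z|\leq1$. Its fibres at $z=1$ and $z=p^N$ are $\fE$ and $\fE'$, which proves independence of the lattice. The same observation now gives deformation invariance. Finally, pullback along the absolute Frobenius multiplies $c_i$ by $p^i$, by the splitting principle.
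\end{proof}

\section{Monge--Amp\`ere measures on the moduli space}
\label{sec:MA}

This section prepares the volume count. We bound the total volumes defined by $s$ and $L$ (Proposition~\ref{Green}), and we determine the effect of Frobenius on $L$ (Lemma~\ref{FrobL}).

Metrics on line bundles are written additively, so a metric on the trivial bundle is a function. A {\em Fubini--Study metric} is one of the form $\frac1N\log\max_i|f_i|$, for finitely many sections $f_i$ of the $N$-th power of the bundle without common zero. Call a metric {\em semipositive} if it is locally a uniform limit of Fubini--Study metrics. A {\em model metric} is one which, on compact analytic domains, comes from a formal model of a power of the bundle. Fubini--Study metrics are model metrics. On an open subset of a projective variety, a model metric is locally a difference of Fubini--Study metrics, because model functions extend from compact domains \cite[\S2]{GM}. We use the following standard facts.

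\begin{theorem}[Chambert-Loir--Ducros]
\label{MA}
Let $V$ be an analytic space without boundary, of pure dimension $m$. To metrics $\psi_1,\dots,\psi_m$ that are locally differences of semipositive metrics, one can attach a Radon measure $dd^c\psi_1\wedge\dots\wedge dd^c\psi_m$, with the following properties.
\begin{enumerate}
\item It is symmetric, multilinear and local on $V$. For semipositive metrics it is positive, and weakly continuous under locally uniform convergence.
\item For model metrics, it is the atomic measure given by the intersection numbers on the proper components of the special fibre of a model. In particular, for model metrics:
\begin{enumerate}
\item It is zero if one of the models is numerically trivial, i.e., has degree $0$ on each proper curve of the special fibre.
\item If $V$ is projective, its total mass is the intersection number of the line bundles.
\item If $R=dd^c\psi_2\wedge\dots\wedge dd^c\psi_m$, and $\chi,\phi$ are model functions with $\chi$ compactly supported, then $\int\chi\,dd^c\phi\wedge R=\int\phi\,dd^c\chi\wedge R$.
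\end{enumerate}
\item Let $f:V'\to V$ be a proper generically finite surjection of irreducible spaces. The direct image of the measure attached to the $f^*\psi_i$ is $\deg(f)$ times the measure attached to the $\psi_i$.
\end{enumerate}
\end{theorem}
\begin{proof}
The construction and the comparison with models are in \cite{CLD}; see also \cite{Vilsmeier} for the treatment by formal models. Property (2c) is the commutativity of intersection products, and (3) follows from the projection formula by approximation.
\end{proof}

Let $(T,D,\cE)$ be as in Proposition~\ref{Families}, with $m=\dim T$. A {\em basis metric} on $L$ is the Fubini--Study metric $\log\max_i|f_i|$ attached to a basis $(f_i)$ of $H$. It is defined both on $M$ and on $T$.

\begin{proposition}[The radius as a Green function]
\label{Green}
The function $s$ on $T^\circ$ has the following properties.
\begin{enumerate}
\item It is semipositive. More precisely, it is a locally uniform limit of functions $(\alpha_N-\alpha_0)/N$, where the $\alpha_N$ are Fubini--Study metrics on one line bundle over $T^\circ$.
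\item For each $c$, the set $\{s\leq c\}$ is compact.
\item If $a+b=m$ and $\psi$ is a basis metric, then
\[ \int_{T^\circ}(dd^cs)^b\wedge(dd^c\psi)^a\leq(D^b\cdot L^a).\]
In particular, this integral is finite, and it vanishes if $b>m/2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose an affine open $U\subset\cX$ that meets $X$ and has \'etale coordinates, and use its completion as a chart. For a sufficiently ample line bundle $A$ on $T$, choose finitely many generators $v_j$ of $\cE\otimes A$ and $v'_j$ of $\cE^\vee\otimes A$ over $U_C\times T$. For $|\nu|\leq N$ we have
\[ \langle v'_{j'},\partial^{[\nu]}v_j\rangle\in H^0(T,A^{2}(ND))\otimes\cO(U_C).\]
Expand these elements in terms of finitely many functions on $U_C$ that are orthonormal for the Gauss norm. The coefficients are sections of $A^2(ND)$. They have no common zero on $T^\circ$, by the terms with $\nu=0$. They have none on $D$ either, because there $\partial_l^{N}$ restricts to the $N$-th power of a component $\theta_l$ of the Higgs field, and some $\theta_l$ is not nilpotent. So they define a Fubini--Study metric $\alpha_N$ on $A^2(ND)$.

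Over $T^\circ$, the local potentials of $\alpha_N$ are the functions $a_N$, so Lemma~\ref{Uniform} gives (1). The measure $(dd^c\alpha_N/N)^b\wedge(dd^c\psi)^a$ on $T$ is positive of mass $((D+\frac2NA)^b\cdot L^a)$. Passing to the weak limit on $T^\circ$ gives (3).

For (2), let $\tau$ be a local equation of $D$ near one of its points. On a small neighbourhood, the norms $\|\tau\partial_l\|_t$ are bounded above. Since some $\theta_l^n$ is nonzero, $\max_l\|(\tau\partial_l)^n\|_t$ is bounded below by a positive constant. Taking $i=n$ in \eqref{eq:DR} shows that $\max_{j<n}(p^{s}|\tau|)^{n-j}$ is bounded below by a positive constant. Hence $s\geq-\log|\tau|-O(1)$, so $s$ tends to $\infty$ along $D$.
\end{proof}

On the open set $\{s<1/e\}\subset T^\circ$, let $g_r$ be the map to $M$ classifying $(F^*)^r\cE$. Thus $g_0=\pi$ and $s\circ g_r=s/p^r$.

\begin{lemma}[Frobenius multiplies the polarization by $p$]
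\label{FrobL}
On every compact analytic domain $V\subset\{s<1/e\}$, the line bundle $g_r^*L\otimes\pi^*L^{-p^r}$ has a numerically trivial formal model.
\end{lemma}
\begin{proof}
Choose a flat $\epsilon$-lattice $\fE$ over a model $\fV$, with $\max_Vs<\epsilon<1/e$. Evaluate $\fE^{(r)}=(F^*)^r\fE$ on the chart given by $\cX$. It is flat over $\fV$ and $\cX$ is smooth, so it is a perfect complex. By \eqref{eq:det}, the line bundle $\mathfrak{L}_r=\det R\Gamma(\cY,\fE^{(r)}\otimes^Lu)$ on $\fV$ is a model of $g_r^*L$.

Let $\Gamma\to\fV_k$ be a map from a smooth proper curve, and let $\mathcal{F}$ be the derived pullback of $\fE_k^{(r)}$ to $Y\times\Gamma$. Let $F_Y:Y\to Y^\sigma$ be the relative Frobenius. By Construction~\ref{Lattices} and the projection formula,
\[ \deg_\Gamma\mathfrak{L}_{r+1}=\deg\det R\Gamma(Y^\sigma,\mathcal{F}^\sigma\otimes F_{Y*}u).\]
By Grothendieck--Riemann--Roch, the right side is a linear function of the rank and the Euler characteristic of $F_{Y*}u$. These are $p\cdot\mathrm{rank}(u)$ and $\chi(Y,u)=0$, which are also the rank and the Euler characteristic of $p\cdot u^\sigma$. Hence $\deg_\Gamma\mathfrak{L}_{r+1}=p\deg_\Gamma\mathfrak{L}_r$, and $\mathfrak{L}_r\otimes\mathfrak{L}_0^{-p^r}$ is the required model.
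\end{proof}

\section{Deforming isocrystals to convergent isocrystals}

We can now carry out the volume count. Since $\pi:T^\circ\to Z$ is surjective, the following statement implies Theorem~\ref{IntroGap}.

\begin{theorem}
\label{Gap}
Let $T$ be attached to an irreducible component $Z$ of $M$, and let $0<c<1/e$. Every connected component $Q$ of $\{s<c\}\subset T^\circ$ contains a point with $s=0$.
\end{theorem}

Fix such a $Q$ and a basis metric $\psi$, and put $m=\dim Z$. The space $Q$ is smooth and connected, hence irreducible. By Proposition~\ref{Green} (2), the set $Q\cap\{s\leq c'\}$ is compact for every $c'<c$. For $a+b=m$ and $r\geq0$, set
\[ \mathrm{vol}_{a,b}(r)=\int_Q(dd^cg_r^*s)^b\wedge(dd^cg_r^*\psi)^a.\]
We first bound these volumes from below, and then from above.

\begin{lemma}
\label{Lower}
There exist $a,b$ with $a+b=m$ and a constant $\delta>0$ such that $\mathrm{vol}_{a,b}(r)\geq\delta$ for all $r$.
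\end{lemma}
\begin{proof}
Let $\mathcal{P}_r$ be the set of metrics on $Q$ obtained by pulling back basis metrics along $g_r$, and let $\mathcal{P}=\bigcup_r\mathcal{P}_r$. Write $S=dd^cs$. Let $b\leq m$ be the largest integer for which some measure
\[ \mu=S^b\wedge dd^c\psi_1\wedge\dots\wedge dd^c\psi_a,\qquad a=m-b,\quad\psi_j\in\mathcal{P},\]
is nonzero on $Q$.

Such an integer exists, because $b=0$ has this property. Indeed, choose $w\in Q(C)$ at which $\pi$ has injective differential. Choose a basis $(f_i)$ of $H$ with $f_0(w)\neq0$, such that $z_i=f_i/f_0$ for $1\leq i\leq m$ are coordinates centred at $w$ and the remaining $f_i$ vanish to order at least $2$ there. Replace $f_0$ by $\rho f_0$ with $|\rho|$ small. Near $w$, the resulting metric is $\log\max(|\rho|,|z_1|,\dots,|z_m|)$. Its measure has an atom at the Gauss point of the polydisc of radius $|\rho|$.

Fix a nonzero $\mu$ as above, with $\psi_j\in\mathcal{P}_{r_j}$. Choose a rational $c'<c$ with $\mu(Q\cap\{s<c'\})>0$. The function $\chi=\max(s,c')-s$ on $Q$ has compact support, satisfies $0\leq\chi\leq1$, and has $\int\chi\,\mu>0$. Choose $c'<c''<c$ and a compact analytic domain $V\subset Q$ whose interior contains $Q\cap\{s\leq c''\}$. We claim the following:
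\begin{itemize}
\item[$(\ast)$] If $\phi$ is a model function on $V$ and $R$ is a product of $a-1$ factors $dd^c\psi'$ with $\psi'\in\mathcal{P}$, then
\[ \int\chi\,dd^c\phi\wedge S^b\wedge R=0.\]
\end{itemize}
To prove this, we integrate by parts:
\begin{equation}
\label{eq:parts}
\int\chi\,dd^c\phi\wedge S^b\wedge R=\int\phi\,dd^c\chi\wedge S^b\wedge R.
\end{equation}
This holds by Theorem~\ref{MA} (2c) when $s$ is replaced, in both $\chi$ and $S$, by the model functions $(\alpha_N-\alpha_0)/N$ of Proposition~\ref{Green}. For large $N$ the corresponding functions $\chi$ are supported in $Q\cap\{s\leq c''\}$, so \eqref{eq:parts} follows in the limit.

By maximality of $b$, we have $S^{b+1}\wedge R=0$ on $Q$. Therefore
\[ dd^c\chi\wedge S^b\wedge R=dd^c\max(s,c')\wedge S^b\wedge R\]
is a positive measure. Its total mass is $0$, by \eqref{eq:parts} with $\phi=1$. So it is the zero measure, and $(\ast)$ follows from \eqref{eq:parts}.

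By Lemma~\ref{FrobL}, any $\psi'\in\mathcal{P}_r$ can be written on $V$ as the sum of $p^r\psi$, a metric from a numerically trivial model, and a model function. The second summand contributes nothing to our measures, by Theorem~\ref{MA} (2a) and approximation of $s$. The third contributes nothing to the integral of $\chi$, by $(\ast)$. So in such integrals we may replace $\psi'$ by $p^r\psi$, one factor at a time. Put $\delta=\int\chi\,S^b\wedge(dd^c\psi)^a$. Then
\[ \int\chi\,\mu=p^{r_1+\dots+r_a}\delta\qquad\text{and}\qquad\int\chi\,S^b\wedge(dd^cg_r^*\psi)^a=p^{ra}\delta.\]
The first equality shows that $\delta>0$. Proposition~\ref{Green} (3) then forces $b\leq m/2$, that is, $a\geq b$. Since $g_r^*s=s/p^r$, the second equality gives $\mathrm{vol}_{a,b}(r)\geq p^{r(a-b)}\delta\geq\delta$.
\end{proof}

\begin{lemma}
\label{Upper}
For each $r$, there exist an $m$-dimensional component $Z'$ of $M$, with associated map $\pi':T'^\circ\to Z'$, and an open subset $Q_r\subset T'^\circ$, such that $s(Q_r)=p^{-r}s(Q)$ and
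\[ \mathrm{vol}_{a,b}(r)\leq\deg(\pi)\int_{Q_r}(dd^cs)^b\wedge(dd^c\psi)^a.\]
\end{lemma}
\begin{proof}
Since $Q$ is irreducible, $g_r(Q)$ lies in some irreducible component $Z'$. Let $T'_r=\{s<c/p^r\}\subset T'^\circ$. By Proposition~\ref{Descent}, the family on $T'_r$ is the $r$-th Frobenius pullback of a family with $s<c$. Let $g'_r:T'_r\to M$ classify the latter. The equivalence $F^*$ preserves Jordan--H\"older factors. So $g_r$ has the same fibres as $\pi$, the map $g'_r$ has the same fibres as $\pi'$, and for $C$-points $t\in Q$ and $t'\in T'^\circ$ we have
\begin{equation}
\label{eq:corr}
g_r(t)=\pi'(t')\quad\Longleftrightarrow\quad t'\in T'_r\ \text{ and }\ \pi(t)=g'_r(t').
\end{equation}

The general fibre of $g_r$ is finite, so $\dim Z'\geq m$. Choose a pair $(t,t')$ satisfying \eqref{eq:corr} such that $\pi(t)$ lies on no component other than $Z$. The connected component of $T'_r$ through $t'$ is irreducible, so $g'_r$ maps it to $Z$, with finite general fibres. Hence $\dim Z'=m$.

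Let $G\subset Q\times T'_r$ be the reduced closed subspace defined by \eqref{eq:corr}. The left side of \eqref{eq:corr} shows that $G\to Q$ is proper and surjective, since $\pi'$ is. The right side shows that $G\to T'_r$ is proper, since $\pi$ is proper and $Q$ is open and closed in $\{s<c\}$. Choose an irreducible component $G_0$ of $G$ surjecting onto $Q$. The locus in $Z'$ over which $\pi'$ is not finite has dimension less than $m$, so it does not contain $g_r(Q)$. Thus $G_0\to Q$ is generically finite, of some degree $d_1\geq1$.

A general fibre of $G_0\to T'_r$ is contained in a general fibre of $\pi$. The image of $G_0$ is therefore a closed irreducible subspace of dimension $m$ in the smooth space $T'_r$, that is, a connected component $Q_r$. As we are in characteristic $0$, the degree $d_2$ of $G_0\to Q_r$ is at most $\deg(\pi)$.

On $G_0$, the pullbacks of $g_r^*s$ and $g_r^*\psi$ from $Q$ coincide with the pullbacks of $s$ and $\psi$ from $Q_r$. This gives $s(Q_r)=p^{-r}s(Q)$, and Theorem~\ref{MA} (3) gives
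\[ d_1\,\mathrm{vol}_{a,b}(r)=d_2\int_{Q_r}(dd^cs)^b\wedge(dd^c\psi)^a.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Gap}]
By compactness, $s$ attains a minimum $c_0$ on $Q$. Suppose $c_0>0$, and choose $r_0\geq1$ with $c<p^{r_0}c_0$. On $Q_r$ we have $c_0p^{-r}\leq s<cp^{-r}$. So the sets $Q_r$, for $r$ divisible by $r_0$, are pairwise disjoint in the disjoint union of the finitely many spaces $T'^\circ$ of dimension $m$. Take $a,b,\delta$ from Lemma~\ref{Lower}. By Lemma~\ref{Upper}, each $Q_r$ has mass at least $\delta/\deg(\pi)$ for the measure $(dd^cs)^b\wedge(dd^c\psi)^a$. This contradicts the finiteness in Proposition~\ref{Green} (3).
\end{proof}

\begin{corollary}
\label{Deform}
Let $E$ be an isocrystal of rank $n$ on $X$.
\begin{enumerate}
\item It is deformation equivalent to a fibre of a family, over a connected affinoid, that has a convergent fibre. In particular, it is deformation equivalent to isocrystals with arbitrarily small $s$.
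\item The set $\Pi_n$ of deformation classes in rank $n$ is finite, and $F^*:\Pi_n\to\Pi_n$ is bijective.
\end{enumerate}
\end{corollary}
\begin{proof}
Choose $r$ with $p^{-r}<1/e$, and put $c=p^{-r}$. Then $(F^*)^rE$ is a flat bundle on $X_C$ with $s<c$. It has the same semisimplification as $\cE_t$ for some $C$-point $t$ of some $T^\circ$. By Remark~\ref{FlatBundles}, the two are joined by families with $s<c$. By Theorem~\ref{Gap}, the component of $\{s<c\}$ through $t$ contains a point with $s=0$. Join that point to $t$ by a chain of connected affinoid domains in this component, with consecutive interiors overlapping. All the families used have $s<p^{-r}$. By Proposition~\ref{Descent}, they are the $r$-th Frobenius pullbacks of a chain of families starting at $E$. This proves the first sentence of (1). The second follows because $s$ is continuous and $C$-points are dense.

Now fix $0<c<1/e$. By (1), every class in $\Pi_n$ is represented by a $C$-point of one of the finitely many compact sets $\{s\leq c/2\}\subset T^\circ$. Each of these is covered by finitely many connected affinoids in $\{s<c\}$, so $\Pi_n$ is finite. By (1) again, every class contains an isocrystal with $s<1/p$, and this is a Frobenius pullback. So $F^*$ is surjective on $\Pi_n$, hence bijective.
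\end{proof}

\section{Vanishing of syntomic Chern classes of crystals}

It remains to translate Corollary~\ref{Deform} into a statement about cycles. A transfer argument lets us work slightly more generally than in the introduction.

\begin{theorem}[Chern classes of crystals]
\label{ChernMain}
Let $X'/k$ be a smooth proper variety admitting a generically finite surjection $f:X\to X'$ of degree prime to $p$ from a liftable $X$. Let $E$ be a perfect complex on $X'$ that lifts to a crystal of perfect complexes on $(X'/W)_\crys$. Then for all $i>0$:
\begin{enumerate}
\item The class $c_i(E)\in\CH^i(X')$ is the sum of an algebraically trivial class and a torsion class of order prime to $p$. It admits a compatible system of $p$-power divisions.
\item We have $c_i^\Syn(E)=0$ in $H^{2i}_\Syn(X',\mathbf{Z}_p(i))$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first show that the image of $c_i(E)$ in $A^i(X')$ is killed by an integer prime to $p$. Since $f_*f^*=\deg(f)$, we may assume $X'=X$ for this. The cohomology objects of a crystal of perfect complexes on $X$ are coherent crystals, and the derived value on $X$ of a $p$-power torsion coherent crystal has class $0$ in $K_0(X)$; see \cite[Remarks 5.8 and 5.10]{Bhatt}. So $[E]\in K_0(X)$ is an integral combination of classes $[\fE(X)]$, with $\fE$ a $p$-torsionfree coherent crystal. By the Whitney formula, it suffices to treat one such class.

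Let $E_0$ be the isocrystal attached to $\fE$ in Example~\ref{Crystals}. By Corollary~\ref{Deform} (2), it is deformation equivalent to $(F^*)^rE_0$ for some $r\geq1$. Lemma~\ref{ChernDeform} then gives
\[ (p^{ri}-1)\,c_i(\fE(X))=0\quad\text{in}\quad A^i(X),\]
as required.

Since $k$ is algebraically closed, the algebraically trivial classes form a divisible subgroup of $\CH^i(X')$. If $Nc_i(E)$ is algebraically trivial with $p\nmid N$, we can thus write $Nc_i(E)=N\alpha$ with $\alpha$ algebraically trivial. Then $c_i(E)-\alpha$ is killed by $N$. Both summands admit compatible $p$-power divisions, which proves (1).

For (2), recall that $H^{2i}_\Syn(X',\mathbf{Z}_p(i))=\lim_rH^i_{\text{\'et}}(X',W_r\Omega^i_{\log})$ for $X'$ smooth and proper over $k$ \cite[\S1]{Milne}. The syntomic Chern class is the image of $c_i(E)\in\CH^i(X')$ under the cycle class map \cite{Gros}. The $r$-th group in the limit is killed by $p^r$, and $c_i(E)$ is divisible by $p^r$ by (1). So every component of $c_i^\Syn(E)$ vanishes.
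\end{proof}

\begin{remark}[The non-liftable case]
\label{NonLift}
The definitions in \S\ref{sec:Isoc} make sense for any smooth projective $k$-variety, and the proof above shows that Theorem~\ref{IntroChern} holds whenever Theorem~\ref{IntroDeform} (2) does. We used the lift in two ways. It provides the compactified families of Proposition~\ref{Families}, and it gives access to complex Hodge theory, which is the source of the inequality $a\geq b$ in Lemma~\ref{Lower}. We do not know a substitute for the second input. Does every isocrystal on an arbitrary smooth projective $k$-variety deform to a convergent one?
\end{remark}

\end{document}
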